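\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Equ}{Equ}
\DeclareMathOperator{\adj}{adj}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\begin{document}

\title[Moduli spaces of framed covers]{Moduli spaces of framed covers of $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

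\begin{abstract}
Let $X$ be a rigid analytic space over a complete algebraically closed extension of $\bQ_p$, with a base point $x$. A {\it framed cover} of $X$ is a finite \'etale cover together with a point above $x$. We show that the connected framed covers of given degree of the fibres of a smooth proper morphism have a moduli space, and that this space is finite \'etale over the base. It follows that a proper rigid space, or a Zariski open subset of one, has only finitely many \'etale covers of each degree, and that the \'etale fundamental group is constant in smooth proper families. Nothing is assumed about algebraicity, the reduction of $X$, or the monodromy groups.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complete algebraically closed extension $K$ of $\bQ_p$. Let $X$ be a rigid analytic space over $K$ and $x\in X(K)$. A {\it framed cover} $(Y,y)$ of $X$ consists of

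(a) a finite \'etale morphism $Y\to X$, called a {\it cover} for short,

(b) a point $y\in Y(K)$ above $x$.

\noindent
Isomorphisms of framed covers are required to preserve the marked points. If $\cA$ is the sheaf of $\cO_X$-algebras defining $Y$, then $y$ is a homomorphism from $\cA$ to the skyscraper sheaf at $x$. So a framed cover is a framed sheaf as in \cite{FL}, equipped with a multiplication. We will construct moduli spaces of such objects and use them to answer two questions. Does a proper rigid space have only finitely many covers of each degree? Is its \'etale fundamental group invariant under smooth deformations?

The construction takes place over a base. Let $f:X\to S$ be a smooth proper morphism of rigid spaces with connected geometric fibres, and let $x$ be a section. For a rigid space $T$ over $S$, a {\it connected framed cover} of $X_T/T$ is a cover $Y\to X_T:=X\times_ST$ whose geometric fibres over $T$ are connected, together with a lifting $y:T\to Y$ of $x_T$. Write $P_d(T)$ for the set of isomorphism classes of those of degree $d$.

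\begin{thm}\label{main}
The functor $P_d$ is represented by a finite \'etale $S$-space $H_d$. The fibre of $H_d$ at any geometric point $s$ of $S$ is the set of isomorphism classes of connected framed covers of $X_s$ of degree $d$.
\end{thm}

The essential word here is {\it finite}. It leads to an affirmative answer to both questions.

\begin{thm}\label{small}
Let $X$ be a connected Zariski open subset of a proper rigid space over $K$, possibly singular. Then $X$ has only finitely many covers of each degree, up to isomorphism. Equivalently, there are only finitely many continuous homomorphisms from $\pi_1(X)$ to any given finite group.
\end{thm}

\begin{thm}\label{const}
Let $f:X\to S$ be smooth and proper with connected geometric fibres, and let $S$ be connected.

(a) If $f$ has a section, then for every geometric point $s$ the sequence
$$1\to\pi_1(X_s)\to\pi_1(X)\to\pi_1(S)\to1$$
is exact and split.

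(b) Whether or not there is a section, the profinite groups $\pi_1(X_s)$ are isomorphic to each other. If one geometric fibre is algebraic, they are all topologically finitely presented.
\end{thm}

Quasi-compactness would not be enough for these results: the equations $w^p=1+at$, $|a|<1$, define infinitely many covers of the unit disc. Over fields of characteristic $p$ Theorem \ref{main} is false, as ordinary elliptic curves can specialize to supersingular ones. We also point out that topological finite generation of $\pi_1(X)$ is a stronger property than the one in Theorem \ref{small}. We obtain it for deformations of algebraic varieties, but we do not prove it in general.

For projective varieties, the finiteness of the set of covers of given degree is a theorem of Lang and Serre \cite{LS}. Finite generation, and deformation invariance in characteristic $0$, are due to Grothendieck \cite[X]{SGA1}. For compact complex manifolds all of this follows from topology. Neither approach applies to a non-algebraic rigid space. Such a space need not contain any proper curve, and most of its covers are not topological coverings.

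In the rigid setting the closest earlier results concern abelian coefficients. The cohomology of a smooth proper space with finite coefficients is finite, by Huber \cite{Hu} for torsion prime to $p$ and by Scholze \cite{Sch2} for $p$-torsion. Local constancy of the $p$-torsion cohomology in families is proved in \cite[10.5.1]{SW}. Extensions to open and to singular spaces are due to Diao, Lan, Liu and Zhu \cite{DLLZ} and to Bhatt and Hansen \cite{BH}. By induction these theorems give Theorem \ref{small} for {\it solvable} finite groups. This induction cannot rule out a quotient such as an infinite power of $A_5$, all of whose open subgroups have finite abelianization. In another direction, Achinger, H\"ubner, Lara and Stix \cite{AHLS} have shown that the {\it tame} fundamental group is topologically finitely generated. As far as we know, both questions were open for non-solvable groups of order divisible by $p$, even for spaces with good reduction.

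The plan of the construction is taken from Flenner and L\"ubke \cite{FL}. A framing removes the automorphisms, so that isomorphism classes form a sheaf. One then represents the locus where two framed objects agree, and glues local families. We carry out these steps in Sect.\ 3. The additional difficulty is to show that no new covers appear on nearby fibres. In Sect.\ 4 we prove that all covers of degree $d$ can locally be described by a bounded number of functions of bounded size, and we deduce that any collection of covers has a limit. Here we use toric towers and almost purity in the manner of Faltings and Scholze \cite{Fa}, \cite{Sch2}, together with estimates from Sect.\ 2 that are uniform in the cover. The combination of boundedness with rigidity goes back to \cite{LS}. The theorems are proved in Sects.\ 5 and 6.

\section{Preparations}

Rigid spaces are adic spaces locally of finite type over the ground field. The letter $L$ denotes a complete algebraically closed extension of $K$ with a real absolute value. A {\it geometric point} of $S$ is a morphism $s:\Spa(L,\cO_L)\to S$, and the fibre $X_s$ is a rigid space over $L$. The supremum seminorm on an affinoid $V$ is written $|\cdot|_V$, or just $|\cdot|$.

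In one variable, results of the following kind are due to Dwork and Robba \cite{DR} and to L\"utkebohmert \cite{Lu}. We include a proof.

\begin{lem}\label{split}
A cover $V$ of degree $d$ of the closed unit polydisc over $L$ splits over the concentric polydisc of radius $|p^2d!|$.
\end{lem}

\begin{proof}
Let $F$ be the completion of the fraction field of $L\langle t_1,\dots,t_n\rangle$ for the Gauss norm. This field is stable \cite[5.3.2, 3.6.2]{BGR} and its value group is divisible. Hence every finite extension of $F$ has the same value group as $F$, and its degree equals its residue degree.

Let $F'/F$ be a Galois extension of degree dividing $d!$. Its inertia group is a $p$-group, so $F'$ is reached by an unramified extension followed by extensions of degree $p$. In each step the residue extension is simple. If $\theta$ lifts a generator and $Q$ is its minimal polynomial, then the $\theta^k$ with $0\le k<\deg Q$ form an orthonormal basis. In the unramified step $|Q'(\theta)|=1$. In the other steps $Q'(\theta)=p\theta^{p-1}+\cdots$, so $|Q'(\theta)|\ge|p|$ by orthonormality.

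A derivation $\partial$ satisfies $\partial\theta=-Q^\partial(\theta)/Q'(\theta)$, where $Q^\partial$ is obtained by differentiating the coefficients. So its operator norm does not grow in the unramified step, and grows at most by the factor $|p|^{-1}$ in each of the others. Thus $\partial_j=\partial/\partial t_j$ has norm at most $|d!|^{-1}$ on $F'$.

The supremum norm of $\cO(V)$ is induced by the spectral norm of $\cO(V)\otimes_{L\langle t\rangle}F$, which is a product of extensions of $F$ of degree at most $d$. Therefore $|\partial^\alpha g|\le|d!|^{-|\alpha|}|g|$ for $g\in\cO(V)$. Let $v$ be a point above the origin. As $|\alpha!|\ge|p|^{|\alpha|}$, the Taylor series
$$\sum_\alpha(\partial^\alpha g)(v)\,t^\alpha/\alpha!$$
converges on the polydisc of radius $|p^2d!|$. Taylor expansion thus defines a section through $v$ over this polydisc. The $d$ sections so obtained split the cover.
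\end{proof}

For the rest of this section $S$ is affinoid, $A=\cO(S)$, and $\bT_S$ is the affinoid with ring $A\langle t_1^{\pm1},\dots,t_n^{\pm1}\rangle$.

\begin{dfn}
A {\it chart} over $S$ is an affinoid $U$ together with a finite \'etale morphism $t$ to a rational subdomain of $\bT_S$ and a presentation
$$\cO(U)=A\langle z_1,\dots,z_N\rangle/(F_1,\dots,F_k).$$
For $r\in|K^\times|$ with $r<1$ we put $U(r):=\{|z_1|\le r,\dots,|z_N|\le r\}\subset U$.
\end{dfn}

\begin{lem}\label{charts}
If $X\to S$ is smooth and proper, then there are finitely many charts $U_a$, open in $X$, and an $r<1$ such that the $U_a(r)$ cover $X$.
\end{lem}

\begin{proof}
We pass to Berkovich spaces. Then $X$ is compact and has no boundary over $S$ \cite{Te1}. Near a point $\xi$ choose functions $g_j$ with $|g_j|<1$ whose differentials form a basis of $\Omega_{X/S}$. The functions $t_j=1+g_j$ define a morphism to $\bT_S$ which is \'etale at $\xi$ in the sense of \cite[\S3]{Be2}. Hence some affinoid neighbourhood $U$ of $\xi$ is finite \'etale over a rational neighbourhood of $t(\xi)$. Since $\xi$ lies in the relative interior of $U$ over $S$, there is a presentation of $\cO(U)$ with $|z_j(\xi)|<1$ for all $j$ \cite[2.5]{Be1}. For $r$ close to $1$ the set $U(r)$ is a neighbourhood of $\xi$, and compactness finishes the proof.
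\end{proof}

\begin{lem}\label{norms}
Let $U$ be a smooth affinoid over $S$ with $\cO(U)=A\langle z\rangle/(F_1,\dots,F_k)$. There is a constant $C$ such that the following holds at every geometric point $s$, where $\|\cdot\|$ is the Gauss norm on $L\langle z\rangle$.

(a) Every $g\in\cO(U_s)$ is the image of a series $G\in L\langle z\rangle$ with $\|G\|\le C|g|$.

(b) If $G\in L\langle z\rangle$ maps to $0$ in $\cO(U_s)$, then $G=\sum G_jF_j$ with $\|G_j\|\le C\|G\|$.
\end{lem}

\begin{proof}
Geometric points lift along \'etale surjections. So we may replace $S$ by the members of a finite family of affinoids that covers $S$ in the \'etale topology.

By the flattening theorem \cite{BL} we may then assume that the image $R_0$ of $A_0\langle z\rangle$ in $\cO(U)$ is flat over $A_0$, where $A_0\subset A$ is an admissible formal model. Write $R_0=A_0\langle z\rangle/(F'_1,\dots,F'_l)$. As $R_0\widehat\otimes_{A_0}\cO_L$ is torsion free, (b) holds for the $F'_j$ with $C=1$. The $F'_j$ are fixed $A\langle z\rangle$-linear combinations of the $F_j$, so (b) follows.

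By the reduced fibre theorem \cite[2.1]{BLR} we may also assume that there is a finite $R_0$-algebra $R_1\subset\cO(U)$ which is flat over $A_0$ with geometrically reduced fibres. Then $R_1\widehat\otimes_{A_0}\cO_L$ is the unit ball of $\cO(U_s)$ for the supremum norm. Since $p^mR_1\subset R_0$ for some $m$, we get (a).
\end{proof}

Let $V$ be an affinoid over $\bT_L$ and $q$ a power of $p$. We denote by $V_q$ the cover of $V$ given by $u_j^q=t_j$, $1\le j\le n$. A function $g$ on $V_q$ has a unique expansion
$$g=\sum_{\alpha\in\{0,\dots,q-1\}^n}g_\alpha u^\alpha,\qquad g_\alpha\in\cO(V).$$
The map $g\mapsto g_0$ is a normalized trace in the sense of Tate \cite{Ta}. We need a bound for it that depends only on the degree of $V$ over a chart.

\begin{lem}\label{coeff}
Given a chart $U$ and $d\ge1$, there is a constant $c$ such that
$$|g_\alpha|_V\le c\,|g|_{V_q}$$
for all geometric points $s$, all covers $V\to U_s$ of degree $d$, and all $q$, $g$ and $\alpha$.
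\end{lem}

\begin{proof}
The $A$-linear derivations $\partial/\partial t_j$ of $\cO(U)$ are bounded for a residue norm. Hence the Taylor series of the elements of $\cO(U)$ at any $L$-point of any $U_s$ converge on a polydisc whose radius depends only on $U$. They define a section of $U_s\to\bT_L$ over this polydisc. Combining this with Lemma \ref{split}, we find $\rho\in|K^\times|$, $\rho<1$, depending only on $U$ and $d$, with the following property. For every $v\in V(L)$ the map $V\to\bT_L$ has a section through $v$ over the polydisc of radius $\rho$ around $t(v)$.

We claim that $c=\rho^{-n}$ works. As $g_\alpha=(u^{-\alpha}g)_0$, it suffices to bound $g_0(v)$. After rescaling the coordinates we have $t(v)=(1,\dots,1)$. By means of the section, $g$ becomes a function on $E^n$, where $E=\{|u^q-1|\le\rho\}$, and
$$g_0(v)=q^{-n}\sum_{\zeta\in\mu_q^n}g(\zeta).$$
We can average over one variable at a time, so we may take $n=1$. Then $g_0(v)$ is the sum of the residues on $E$ of
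$$\frac{g(u)\,du}{u\,(u^q-1)}.$$

The set $E$ is a finite disjoint union of closed discs on which $|u|=1$. Parametrize one of them by $u=\zeta+\lambda w$ with $|w|\le1$; here $|\lambda|\le1$. The function $u^q-1$ maps this disc onto the disc of radius $\rho$. So $u^q-1=\varepsilon(w)Q(w)$, where $Q\in\cO_L[w]$ is monic and $\varepsilon$ is a unit of constant absolute value $\rho$. The sum of the residues on our disc is the coefficient of $w^{\deg Q-1}$ in the remainder of $\lambda g/(u\varepsilon)$ under Weierstrass division by $Q$. Its absolute value is therefore at most $\rho^{-1}|g|$.
\end{proof}

Consider now a filtered direct system of commutative Banach $K$-algebras whose transition maps do not increase norms. Its direct limit $R$ carries the infimum seminorm. We call the separated completion $\widehat R$ the {\it completed direct limit}. The following approximation theorem is \cite[2.6.8]{KL}.

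\begin{thm}\label{approx}
Base change is an equivalence from the category of finite \'etale $R$-algebras to the category of finite \'etale $\widehat R$-algebras.
\end{thm}

\section{Connected framed covers}

In this section $f:X\to S$ and $x$ are as in Theorem \ref{main}. We will use the Stein factorization $Z\to T'\to T$ of a smooth proper morphism $Z\to T$. Here $T'\to T$ is finite \'etale, $Z\to T'$ has connected geometric fibres, and the factorization commutes with base change. This standard fact follows from Kiehl's finiteness theorem \cite{Ki} as in \cite[III 7.8.10]{EGA}.

For $a,b\in P_d(T)$ let $\Equ(a,b)$ be the subfunctor of $T$ on which $a$ and $b$ agree. The next statement is the counterpart of \cite[4.1]{FL}.

\begin{pro}\label{equ}${}$

(a) Connected framed covers have no non-trivial automorphisms, and $P_d$ is a sheaf for the \'etale topology.

(b) $\Equ(a,b)$ is represented by an open and closed subset of $T$. A geometric point lies in this subset if and only if the fibres of $a$ and $b$ at that point are isomorphic.
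\end{pro}

\begin{proof}
Let $(Y,y)$ and $(Y',y')$ represent $a$ and $b$. The section $(y,y')$ of $Y\times_{X_T}Y'\to T$ induces a section of the Stein factorization. Its preimage is the unique open and closed subspace $W\subset Y\times_{X_T}Y'$ that contains $(y,y')$ and has connected geometric fibres over $T$. The formation of $W$ commutes with base change.

The graph of an isomorphism of framed covers has these properties, so it equals $W$. Hence there is at most one isomorphism. As covers satisfy \'etale descent, (a) follows.

The projections of $W$ to $Y$ and $Y'$ are surjective covers. So $W$ is the graph of an isomorphism precisely when it has degree $d$ over $X_T$. This degree is a locally constant function on $T$, which proves (b).
\end{proof}

Next we extend covers of a fibre to families.

\begin{lem}\label{spread}
Let $S$ be a reduced affinoid and $(T_\lambda)$ a cofiltered system of reduced affinoids over $S$. Assume that the completed direct limit of the rings $\cO(T_\lambda)$, with their supremum norms, is a field $L$ defining a geometric point $s$. Then every cover, or framed cover, of $X_s$ is induced by one of $X_{T_\lambda}$ for some $\lambda$.
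\end{lem}

\begin{proof}
For an affinoid open set $U\subset X$, the ring $\cO(U_s)$ is the completed direct limit of the rings $\cO(U)\widehat\otimes_{\cO(S)}\cO(T_\lambda)$. By Theorem \ref{approx}, covers of $U_s$, morphisms between them and identities between morphisms all come from a finite stage. Apply this to the members of a finite affinoid covering of $X$ and to their double and triple intersections. The framing is treated by the same argument with $S$ in place of $U$.
\end{proof}

\begin{cor}\label{field}
If $X$ is smooth, proper and connected over $K$, then every cover of $X_L$ is the base change of a cover of $X$.
\end{cor}

\begin{proof}
It is enough to treat a connected cover, which we equip with a framing. For a finite subset $\lambda\subset\cO_L$, let $A_\lambda$ be the quotient of the Tate algebra in variables indexed by $\lambda$ by the kernel of its natural map to $L$. These affinoid domains form a filtered system. If $g\in A_\lambda$ has absolute value at most $|b|$ in $L$, where $b\in K^\times$, then its supremum norm is at most $|b|$ once $g/b$ has been added to $\lambda$. So the completed direct limit is $L$.

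By Lemma \ref{spread} our framed cover is a geometric fibre of a framed cover $\cY$ of $X\times T$, where $T$ is a connected affinoid. The Stein factorization shows that all geometric fibres of $\cY\to T$ are connected. Choose $\tau\in T(K)$. By Proposition \ref{equ}, the locus where $\cY$ agrees with $\cY_\tau\times T$ is open and closed. It contains $\tau$, so it is all of $T$.
\end{proof}

\section{Covers of bounded height}

In this section $S$ is again affinoid. Let $V\to W$ be a cover of reduced affinoids. We write $\Tr:\cO(V)\to\cO(W)$ for the trace; it satisfies $|\Tr g|\le|g|$. We denote by
$$e\in\cO(V)\otimes_{\cO(W)}\cO(V)=\cO(V\times_WV)$$
the characteristic function of the diagonal.

\begin{dfn}
Let $h$ be a positive integer. The cover $V\to W$ has {\it height at most $h$} if $e=\sum_{j=1}^ha_j\otimes b_j$ with $|a_j|_V\le h$ and $|b_j|_V\le h$.
\end{dfn}

We first bound the size of the functions, and then their number.

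\begin{lem}\label{diag}
Given a chart $U$ and $d\ge1$, there is a constant $c_1\ge1$ with the following property. For every geometric point $s$ and every cover $V\to U_s$ of degree $d$ there are finitely many $a_j,b_j\in\cO(V)$ with
$$|a_j|\le c_1,\qquad|b_j|\le c_1,\qquad\Big|e-\sum_ja_j\otimes b_j\Big|<1.$$
\end{lem}

\begin{proof}
Put $V^{(2)}=V\times_{U_s}V$. Choose $c\ge1$ as in Lemma \ref{coeff}, valid for both degrees $d$ and $d^2$.

Let $R_\infty$ and $B_\infty$ be the completed direct limits over $q$ of the rings $\cO((U_s)_q)$ and $\cO(V_q)$, with their supremum norms. By \cite[4.4, 4.5]{Sch2} they are perfectoid $L$-algebras, and $B_\infty=\cO(V)\otimes_{\cO(U_s)}R_\infty$ is finite \'etale over $R_\infty$. The almost purity theorem \cite[7.9]{Sch1} says that $B_\infty^\circ$ is almost finite \'etale over $R_\infty^\circ$. In particular, $pe$ lies in the image of $B_\infty^\circ\otimes_{R_\infty^\circ}B_\infty^\circ$.

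Write $pe$ as a finite sum of such tensors and approximate the factors at a finite level. Every $L$-point of $V^{(2)}_q$ lifts to a compatible system of points of the tower. So for large $q$ we obtain functions $f_k,g_k$ on $V_q$ of norm at most $1$ with
$$\Big|pe-\sum_kf_k\otimes g_k\Big|_{V^{(2)}_q}<|p|/c .$$
Take the coefficient of $u^0$. Since $e$ is already a function on $V^{(2)}$, Lemma \ref{coeff} gives
$$\Big|pe-\sum_{k,\alpha}(f_k)_\alpha\otimes(u^\alpha g_k)_0\Big|_{V^{(2)}}<|p| .$$
By the same lemma all factors in this sum have norm at most $c$. Dividing by $p$, we get the assertion with $c_1=c/|p|$.
\end{proof}

\begin{pro}\label{height}
Given a chart $U$, a radius $r<1$ and $d\ge1$, there is an $h$ such that, for every geometric point $s$, every cover of $U_s$ of degree $d$ has height at most $h$ over $U(r)_s$.
\end{pro}

\begin{proof}
Take $a_1,\dots,a_m$ and $b_1,\dots,b_m$ as in Lemma \ref{diag}. For a subset $J\subset\{1,\dots,m\}$ with $d$ elements put
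$$\Gamma_J=\big(\Tr(b_ja_k)\big)_{j,k\in J},\qquad\Delta_J=\det\Gamma_J\in\cO(U_s).$$
Then $|\Delta_J|\le c_1^{2d}$.

At an $L$-point of $U_s$ with fibre $\{v_1,\dots,v_d\}$ consider the $d\times m$ matrices $\ba=(a_j(v_i))$ and $\bb=(b_j(v_i))$. Let $\ba_J,\bb_J$ be the square submatrices with columns in $J$. At this point $\Gamma_J=\bb_J^T\ba_J$, and $\ba\bb^T$ is congruent to the unit matrix modulo the maximal ideal of $\cO_L$. The Cauchy--Binet formula therefore gives
\begin{equation}\label{cb}
\Big|1-\sum_J\Delta_J\Big|<1 .
\end{equation}
Moreover, $\ba_J\adj(\Gamma_J)\bb_J^T$ is $\Delta_J$ times the unit matrix. This means that
\begin{equation}\label{cramer}
\Delta_J\,e=\sum_{j,k\in J}\adj(\Gamma_J)_{jk}\;a_j\otimes b_k .
\end{equation}

By Lemma \ref{norms}(a), $\Delta_J$ is represented by a series of Gauss norm at most $Cc_1^{2d}$. Choose $D$ with $Cc_1^{2d}r^D<1$, and let $\Delta'_J$ be the part of degree $<D$ of this series. Then $|\Delta_J-\Delta'_J|<1$ on $U(r)_s$. The $\Delta'_J$ lie in a space of polynomials whose dimension $M$ is independent of $s$ and of the cover.

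The $\cO_L$-module spanned by the $\Delta'_J$ is finitely generated and torsion free, hence free of rank at most $M$. By Nakayama's lemma it is generated by at most $M$ of them, say by the $\Delta'_{J_\nu}$. Write $\sum_J\Delta'_J=\sum_\nu\lambda_\nu\Delta'_{J_\nu}$ with $\lambda_\nu\in\cO_L$, and put $w=\sum_\nu\lambda_\nu\Delta_{J_\nu}$. By \eqref{cb} we have $|1-w|<1$ on $U(r)_s$. So there $w$ is a unit with $|w^{-1}|\le1$, and
$$e=w^{-1}\sum_\nu\lambda_\nu\Delta_{J_\nu}e .$$
By \eqref{cramer} the right hand side is a sum of at most $Md^2$ tensors whose factors have norm at most $c_1^{2d-1}$.
\end{proof}

We now form limits. Let $(s_i)_{i\in I}$ be geometric points of $S$, with fields $L_i$, and fix an ultrafilter on $I$. The words {\it almost all} and the symbol $\lim$ refer to this ultrafilter.

For a smooth affinoid $W$ over $S$, let $\cR(W)$ be the ring of families $g_i\in\cO(W_{s_i})$ with $\sup_i|g_i|<\infty$, two families being identified if they agree for almost all $i$. Let $\widehat\cR(W)$ be its quotient by the ideal of families with $\lim|g_i|=0$. These two rings are the direct limit and the completed direct limit of the Banach algebras of bounded families indexed by the members of the ultrafilter. So Theorem \ref{approx} applies to them.

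The same construction applied to the fields $L_i$ gives a complete valued field $L$. It is algebraically closed, because monic polynomials of fixed degree with bounded coefficients have bounded roots. The map $\cO(S)\to L$ is a geometric point $s$, which we call the {\it limit} of the $s_i$. It satisfies $|g(s)|=\lim|g(s_i)|$ for $g\in\cO(S)$. The natural maps from $\cO(W)$ and from $L$ induce a continuous homomorphism
$$\beta:\cO(W_s)=\cO(W)\widehat\otimes_{\cO(S)}L\longrightarrow\widehat\cR(W),$$
which is functorial in $W$.

A collection of covers $V_i\to W_{s_i}$ of degree $d$ will be called {\it bounded} if there is a common bound for their heights. We attach to it the $\cR(W)$-algebra $\cB$ of bounded families $g_i\in\cO(V_i)$, modulo equality for almost all $i$.

\begin{lem}\label{ultra}${}$

(a) $\cB$ is finite \'etale of degree $d$ over $\cR(W)$, and its formation commutes with restriction to affinoid open subsets of $W$.

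(b) The fibres $\cV_{s_i}$ of a cover $\cV\to W$ of degree $d$ form a bounded collection, with algebra $\cO(\cV)\otimes_{\cO(W)}\cR(W)$.

(c) Given a second bounded collection $(V'_i)$, every $\cR(W)$-algebra homomorphism $\cB\to\cB'$ is induced by morphisms of covers $V'_i\to V_i$. These are defined, and uniquely determined, for almost all $i$.
\end{lem}

\begin{proof}
For each $i$ write $e=\sum_{j=1}^ha_j\otimes b_j$ with factors of norm at most $h$. Evaluation at points shows that
$$g=\sum_j\Tr(gb_j)\,a_j=\sum_j\Tr(ga_j)\,b_j,\qquad\sum_ja_jb_j=1$$
for $g\in\cO(V_i)$. As the trace does not increase norms, these identities hold in $\cB$ as well. They show that $\cB$ is finite projective over $\cR(W)$, that $\Tr$ is its trace, and that the trace form is perfect. So $\cB$ is finite \'etale, of degree $\Tr(1)=d$.

They also show that $\cB$, like each $\cO(V_i)$, is the algebra with generators $a_1,\dots,a_h$ and relations
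$$g=\sum_j\Tr(gb_j)\,a_j\qquad\text{for }g=1,\ g=a_k,\ g=a_ka_l .$$
This finite presentation commutes with restriction, which completes (a). For (b), take the $a_j,b_j$ to be the restrictions of functions on $\cV$. Finally, a homomorphism $\cB\to\cB'$ is an $h$-tuple of elements of $\cB'$ satisfying finitely many equations. An equation holds in $\cB'$ if and only if it holds for almost all $i$, and (c) follows.
\end{proof}

\begin{thm}\label{limit}
Let $X\to S$ be smooth and proper, and let $Y_i\to X_{s_i}$ be covers of degree $d$. Then the fibre $X_s$ at the limit point has a cover $Y$ of degree $d$ with the following property. If $\cY\to X$ is a cover of degree $d$ with $\cY_s\cong Y$, then $\cY_{s_i}\cong Y_i$ for almost all $i$.
\end{thm}

\begin{proof}
Choose charts $U_a$ and $r$ as in Lemma \ref{charts}, and $\lambda\in K$ with $r<|\lambda|<1$. Put $W_a=U_a(r)$ and $W'_a=U_a(|\lambda|)$. Let $W$ be an intersection of at most three of the $W_a$, and let $W'$ be the corresponding intersection of the $W'_a$. Denote by $z$ the list of the coordinates of all the charts involved. Since $X$ is separated, $W'$ is affinoid, and there is a presentation $\cO(W')=\cO(S)\langle z/\lambda\rangle/(F_1,\dots,F_k)$. The subset $W$ is given by $|z|\le r$.

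We first construct a homomorphism
$$\mu:\cR(W')\longrightarrow\cO(W_s).$$
By Lemma \ref{norms}(a), a bounded family $(g_i)$ is represented by series $G_i\in L_i\langle z/\lambda\rangle$ of bounded Gauss norm. Taking the class in $L$ of each coefficient, we get a power series $G$ in $z/\lambda$ with bounded coefficients. It converges for $|z|\le r$, and we let $\mu((g_i))$ be its restriction to $W_s$.

The passage from $(G_i)$ to $G$ respects sums and products. If the $G_i$ represent $0$, then Lemma \ref{norms}(b) shows that $G$ is a combination of the $F_j$ whose multipliers are series with bounded coefficients. So $G$ vanishes on $W_s$. Hence $\mu$ is a well defined ring homomorphism. It commutes with restriction to smaller intersections, since the same series can be used there.

The terms of degree $\ge D$ in the $G_i$ and in $G$ are bounded on $|z|\le r$ by a fixed multiple of $(r/|\lambda|)^D$. It follows that
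\begin{equation}\label{factor}
\beta\circ\mu:\cR(W')\to\widehat\cR(W)\quad\text{is the map induced by restriction.}
\end{equation}

By Proposition \ref{height} the $Y_i$ form a bounded collection over each $W'_a$, and hence over each $W'$ and $W$. Denote the associated algebras by $\cB(W')$ and $\cB(W)$. By Lemma \ref{ultra}(a), the base changes of the $\cB(W')$ along $\mu$ are finite \'etale of degree $d$ and compatible with restriction. They glue to a cover $Y$ of $X_s$.

Suppose now that $\cY_s\cong Y$. Applying $\beta$ and using \eqref{factor}, we obtain isomorphisms
$$\cO(\cY|_W)\otimes_{\cO(W)}\widehat\cR(W)\;\cong\;\cB(W)\otimes_{\cR(W)}\widehat\cR(W)$$
that are compatible with restriction. By Theorem \ref{approx} they lift uniquely to isomorphisms over $\cR(W)$, and by uniqueness the lifts are again compatible. There are only finitely many sets $W$. So Lemma \ref{ultra}(b), (c) yields, for almost all $i$, isomorphisms between $\cY_{s_i}$ and $Y_i$ over the sets $(W_a)_{s_i}$ which agree on the overlaps. These sets cover $X_{s_i}$.
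\end{proof}

\section{Proof of Theorem 1.1}

We treat a single fibre first.

\begin{pro}\label{finite}
A smooth proper rigid space over $K$ has only finitely many covers of degree $d$, up to isomorphism.
\end{pro}

\begin{proof}
We may assume that the space $X$ is connected. Suppose that $Y_1,Y_2,\dots$ are pairwise non-isomorphic covers of degree $d$. Apply Theorem \ref{limit} with $S=\Spa(K,\cO_K)$, with all $s_i$ equal to the identity, and with a non-principal ultrafilter. This gives a cover $Y$ of $X_L$. By Corollary \ref{field} it is the base change of a cover $\cY$ of $X$. Then $Y_i\cong\cY$ for infinitely many $i$, a contradiction.
\end{proof}

As $K$ was arbitrary, Proposition \ref{finite} and Corollary \ref{field} hold for all geometric fibres of the morphism $f$ in Theorem \ref{main}.

\begin{pro}\label{complete}
Every point $\sigma\in S$ has an \'etale neighbourhood $S'$ with finitely many covers $\cY_1,\dots,\cY_m$ of $X_{S'}$ of degree $d$ such that, for every geometric point $s$ of $S'$, every cover of $X_s$ of degree $d$ is isomorphic to some $(\cY_k)_s$.
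\end{pro}

\begin{proof}
Covers and \'etale neighbourhoods are not affected by nilpotents, so we may assume that $S$ is a reduced affinoid. Let $\Omega$ be the completed algebraic closure of the residue field at $\sigma$, and $\bar\sigma$ the geometric point it defines. Extend the valuation of $\sigma$ to $\Omega$. Then $\Omega$ is the completed direct limit of the rings of the corresponding affinoid \'etale neighbourhoods of $\sigma$. Using Proposition \ref{finite} and Lemma \ref{spread}, we replace $S$ by a connected such neighbourhood on which there are covers $\cY_1,\dots,\cY_m$ of $X$ whose fibres at $\bar\sigma$ represent all covers of $X_{\bar\sigma}$ of degree $d$.

We claim that some open neighbourhood of $\sigma$ has the required property. Otherwise, let $I$ be the set of open neighbourhoods of $\sigma$. For each $i\in I$ choose a geometric point $s_i$ in $i$ and a cover $Y_i$ of $X_{s_i}$ of degree $d$ that is isomorphic to none of the $(\cY_k)_{s_i}$. Choose an ultrafilter on $I$ containing all the sets $\{j\in I:j\subset i\}$, and let $s$ be the limit of the $s_i$, with field $L$.

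Let $g\in\cO(S)$ and $b\in K^\times$. If $|g(\bar\sigma)|<|b|$, then $\{|g|\le|b|\}$ is a neighbourhood of $\sigma$. If $|g(\bar\sigma)|>|b|$, then $\{|g|\ge|b|\}$ is one. Therefore $|g(s)|=\lim|g(s_i)|=|g(\bar\sigma)|$. As $L$ is complete and algebraically closed, $s$ factors through $\bar\sigma$.

Let $Y$ be the cover of $X_s$ provided by Theorem \ref{limit}. By Corollary \ref{field} it comes from $X_{\bar\sigma}$, so $Y\cong(\cY_k)_s$ for some $k$. But then $Y_i\cong(\cY_k)_{s_i}$ for almost all $i$, contrary to the choice of the $Y_i$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Take $S'$ and $\cY_1,\dots,\cY_m$ as in Proposition \ref{complete}. After a further \'etale localization, $S'$ is connected and the covers $x^*\cY_k$ of $S'$ are split. By the Stein factorization, the geometric fibres of a given $\cY_k$ are either all connected or all disconnected. Keep the $\cY_k$ of the first kind, equip them with all possible framings, and remove repetitions. We obtain distinct elements $a_1,\dots,a_l\in P_d(S')$.

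By Proposition \ref{equ}(b) no two of the $a_\nu$ agree at any geometric point of $S'$. Thus every connected framed cover of degree $d$ of a geometric fibre over $S'$ is a fibre of exactly one $a_\nu$.

Let $T$ be a rigid space over $S'$ and $a\in P_d(T)$. The sets $\Equ(a,(a_\nu)_T)$ are open, closed and disjoint. They contain all geometric points, so they cover $T$. Hence the restriction of $P_d$ to $S'$ is represented by $S'\times\{1,\dots,l\}$.

By Proposition \ref{equ}(a), $P_d$ is an \'etale sheaf. As finite \'etale spaces satisfy \'etale descent, it is represented by a finite \'etale $S$-space. Its geometric fibres were determined above.
\end{proof}

\section{Proof of Theorems 1.2 and 1.3}

To deal with open spaces we use a variant of Kodaira's logarithmic transformation, with Tate curves as fibres.

\begin{lem}\label{log}
Let $\bar X$ be smooth and proper, and let $X$ be the complement of a normal crossings divisor with smooth components $D_1,\dots,D_k$. Given $d$, there is a smooth proper space $Z$ containing $Z^\circ=X\times(\bG_m/p^\bZ)^k$ as an open subset, such that the pullback to $Z^\circ$ of every cover of $X$ of degree $d$ extends to a cover of $Z$.
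\end{lem}

\begin{proof}
Put $N=d!$. Let $\sigma_j$ be the canonical section of $\cO(D_j)$. Let $E\to\bar X$ be the $\bG_m^k$-torsor of tuples $(v_1,\dots,v_k)$ of non-zero vectors in these line bundles. Define a finite morphism $\tilde Z\to E$ by adjoining functions $w_1,\dots,w_k$ with
$$w_j^Nv_j=\sigma_j .$$
The group $\bZ^k$ acts on $E$ and $\tilde Z$, the $j$-th generator by $(v_j,w_j)\mapsto(p^Nv_j,p^{-1}w_j)$.

The quotient $E/\bZ^k$ is a locally trivial bundle over $\bar X$ whose fibre is a product of Tate curves, so it is proper. The space $Z=\tilde Z/\bZ^k$ is finite over it, hence proper too. Locally $Z$ is given by $z_j=w_j^Nv_j$, where $z_j$ is an equation of $D_j$ and $v_j$ is a coordinate on $\bG_m$. The $z_j$ that vanish at a given point have independent differentials, and for the other $j$ we can solve for $v_j$. So $Z$ is smooth. Over $X$ the coordinates $w_j$ identify $Z$ with $Z^\circ$.

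Let $Y\to X$ be a cover of degree $d$. By the extension theorem of L\"utkebohmert and Hansen (\cite{Lu}, \cite[1.6]{Ha}), it extends to a finite morphism $\bar Y\to\bar X$ with $\bar Y$ normal. Let $Y'$ be the normalization of the union of the components of $\bar Y\times_{\bar X}Z$ that meet the preimage of $Z^\circ$. It is finite over $Z$ and extends the pullback of $Y$.

We check that $Y'\to Z$ is \'etale on completed local rings at $K$-points; normalization commutes with completion by excellence. By Abhyankar's lemma \cite[XIII 5.3]{SGA1}, over a completed local ring of $\bar X$ the cover $Y$ splits once $N$-th roots of the $z_j$ are adjoined. These roots exist in the completed local rings of $Z$, because the $v_j$ are units. So $Y'$ splits over these rings.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Assume first that $X$ is as in Lemma \ref{log}. The projection $Z^\circ\to X$ has a section, so every cover of $X$ of degree $d$ is the pullback of a cover of $Z$ under one fixed morphism $X\to Z$. Proposition \ref{finite} gives the result.

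In general, resolution of singularities \cite{Te2}, \cite{Te3} provides a proper surjection $X'\to X$, where $X'$ is a finite disjoint union of spaces as in Lemma \ref{log}, and this surjection extends to the compactifications. A cover $Y$ of $X$ induces a cover $Y'$ of $X'$ with a descent datum on $X''=X'\times_XX'$.

These data determine $Y$. Indeed, the graph of an isomorphism $Y'_1\to Y'_2$ respecting the descent data is an open and closed subset of $(Y_1\times_XY_2)\times_XX'$. It is a union of fibres of the proper surjection to $Y_1\times_XY_2$. Its image is therefore open and closed, and has degree $1$ over $Y_1$ and $Y_2$.

There are finitely many possibilities for $Y'$. The space $X''$ is Zariski open in a proper space, so it has finitely many irreducible components \cite{Co}, and hence finitely many connected components. On each connected component there are at most $d!$ isomorphisms between two covers of degree $d$. Thus each $Y'$ carries only finitely many descent data.
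\end{proof}

\begin{proof}[Proof of Theorem 1.3]
(a) We use the exactness criteria of \cite[V 6]{SGA1}. The section splits $\pi_1(X)\to\pi_1(S)$, and the composite $\pi_1(X_s)\to\pi_1(S)$ is trivial.

Exactness in the middle is shown as in \cite[X 1.4]{SGA1}. Let $Y$ be a connected cover of $X$ that has a section over $X_s$, and let $Y\to S'\to S$ be its Stein factorization. Then $Y\to X_{S'}$ is a cover of a connected space. It has degree $1$ over one geometric point of $S'$, so it is an isomorphism.

For injectivity on the left, let $\cY\to X\times_SH_d$ be the universal cover of degree $d$ given by Theorem \ref{main}. Since $H_d\to S$ is finite \'etale, $\cY$ is a cover of $X$. By the description of the fibres of $H_d$, every connected cover of $X_s$ of degree $d$ is a component of the restriction of $\cY$ to $X_s$. As $d$ is arbitrary, $\pi_1(X_s)\to\pi_1(X)$ is injective.

(b) The space $X$ is connected, and every geometric point of $S$ lifts to $X$. After base change along $f$ we may therefore assume that there is a section. By (a), $\pi_1(X_s)$ is then the kernel of $\pi_1(X)\to\pi_1(S)$, and up to isomorphism this kernel does not depend on the base point. If $X_s$ is the analytification of a proper variety, then its covers are algebraic by GAGA. Since the characteristic is $0$, its fundamental group is the profinite completion of a finitely presented group \cite[X, XII]{SGA1}.
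\end{proof}

\end{document}
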